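\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Proof{\noindent{\bf Proof.}~}
\def\qed{\hfill$\square$\smallskip}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\Ran{\mathrm{Ran}\,}

\journal{\empty}

\begin{document}

\begin{frontmatter}

\title{A large twist theorem for unitary maps and boundedness of solutions for Schr\"odinger equations with time periodic potentials of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a large twist theorem for families of unitary operators and apply it to the Schr\"odinger equation
$$
i\partial_t u=-\Delta u+V(t/T,x)u
$$
on a flat torus of any dimension, where $V$ is real, smooth, $1$-periodic in its first variable, and of arbitrary size. For all periods $T$ outside a set of Hausdorff dimension zero, every solution in $H^s$ is bounded and almost periodic in $H^s$. For a generic $V$, boundedness fails on a dense $G_\delta$ set of periods.
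\end{abstract}

\end{frontmatter}

\section{Introduction}

This paper deals with the boundedness and the almost periodicity of the solutions of the linear Schr\"odinger equation
\begin{equation}\label{Sch}
i\partial_t u=-\Delta u+V(t/T,x)u,\qquad x\in\mathbb{T}^d=\mathbb{R}^d/\Gamma .
\end{equation}
Here $\Gamma$ is any lattice in $\mathbb{R}^d$, $T>0$ is the period, and $V\in C^\infty(\mathbb{S}\times\mathbb{T}^d,\mathbb{R})$ with $\mathbb{S}=\mathbb{R}/\mathbb{Z}$. We make no smallness assumption on $V$ or on $T$.

The $L^2$ norm is conserved. The question is whether the forcing can carry a solution to higher and higher frequencies, or whether
\begin{equation}\label{bdd}
\sup_{t\in\mathbb{R}}\|u(t)\|_{H^s}<+\infty .
\end{equation}
This is the quantum counterpart of Littlewood's boundedness problem. Together with the question whether the monodromy operator has pure point spectrum, it is known as the problem of quantum stability. It goes back to the work of Enss and Veseli\'c \cite{EV}, Bellissard \cite{Bel} and Howland \cite{How} in the 1980's.

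For small potentials one can use KAM theory. This was begun by Bellissard \cite{Bel} and developed, for operators with growing spectral gaps, in \cite{DS,BG,LY,Bam,FGN}, among other papers. On the standard torus of any dimension, Eliasson and Kuksin \cite{EK} proved reducibility, and hence (\ref{bdd}), for small analytic potentials which are quasi-periodic in time, after removing a set of frequencies of small measure. Wang \cite{W2} obtained (\ref{bdd}) for certain resonant perturbations on the circle. For the Klein--Gordon equation, Franzoi and Maspero \cite{FM} replaced the smallness of the potential by fast oscillation.

For potentials of arbitrary size the known conclusions are weaker. In the case of growing gaps, Howland \cite{How} showed that there is no absolutely continuous Floquet spectrum, and Nenciu \cite{Nen} bounded the growth of the energy by small powers of $t$. On the standard torus Bourgain \cite{B2} proved, without assuming periodicity in time, that
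\begin{equation}\label{teps}
\|u(t)\|_{H^s}\le C_{s,\epsilon}(1+|t|)^{\epsilon}\|u(0)\|_{H^s}\qquad (s,\epsilon>0,\ t\in\mathbb{R}).
\end{equation}
This bound was extended to other manifolds and to unbounded perturbations in \cite{Del,MR,BM,BGMR,BLM}. For analytic potentials on the circle, $(1+|t|)^\epsilon$ can be replaced by a power of $\log(2+|t|)$ \cite{B1,W1}, and the examples in \cite{B1} show that slow growth does occur.

What is left is to decide whether, for a large periodic potential and a typical period, the solutions really grow or remain bounded. As far as we know, this has been open even for $d=1$. We answer it in all dimensions.

\begin{theorem}\label{B}
For every $V\in C^\infty(\mathbb{S}\times\mathbb{T}^d,\mathbb{R})$ there is a set $\mathcal{E}\subset(0,+\infty)$ of Hausdorff dimension zero with the following property. If $T\notin\mathcal{E}$ and $s\ge0$, there is $C=C(V,T,s)$ such that every solution of Eq.(\ref{Sch}) with $u(0)\in H^s$ satisfies
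$$
C^{-1}\|u(0)\|_{H^s}\le\|u(t)\|_{H^s}\le C\|u(0)\|_{H^s},\qquad t\in\mathbb{R},
$$
and is almost periodic with values in $H^s$. Moreover, there are smooth solutions $e^{-i\lambda_jt}\phi_j(t,x)$, with $\lambda_j\in\mathbb{R}$ and $\phi_j$ of period $T$ in $t$, whose initial values form an orthonormal basis of $L^2(\mathbb{T}^d)$.
\end{theorem}

The mechanism is not tied to the torus. Let $A\ge1$ be a self-adjoint operator on a complex Hilbert space $\cH$, and let $\Pi_\Lambda$ be its spectral projection for $[1,\Lambda]$. Assume that the rank of $\Pi_\Lambda$ is finite and grows at most polynomially in $\Lambda$. Put
$$
\cH^s=D(A^{s/2}),\qquad \|u\|_s=\|A^{s/2}u\|,\qquad \cH^\infty=\bigcap_{s\ge0}\cH^s .
$$
Consider operators $H(\theta)$, $\theta\in\mathbb{S}$, which are elliptic in the following sense.

\medskip
\noindent{\bf (H)} Each $H(\theta)$ is self-adjoint with domain $\cH^2$. There is a constant $c_0$ such that $H(\theta)+c_0\ge1$ and, for every integer $m\ge0$, $H(\theta)+c_0$ is a $C^1$ family of isomorphisms from $\cH^{2m+2}$ to $\cH^{2m}$.
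\medskip

For example, (H) holds for $A=1-\Delta$ and $H=-\Delta+V$ on any closed Riemannian manifold. For such systems, growth slower than every power of $t$ is an exceptional phenomenon.

\begin{theorem}\label{C}
Under (H) there is a set $\mathcal{E}\subset(0,+\infty)$ of Hausdorff dimension zero with the following property. If $T\notin\mathcal{E}$ and the solutions of $i\partial_tu=H(t/T)u$ satisfy (\ref{teps}) in the norms $\|\cdot\|_s$, then
$$
\sup_{t\in\mathbb{R}}\|u(t)\|_s\le C'_{s,\epsilon}\|u(0)\|_{s+\epsilon}\qquad(s,\epsilon>0),
$$
and the monodromy operator has an orthonormal basis of eigenvectors in $\cH^\infty$.
\end{theorem}

Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR} proved (\ref{teps}) for $H_0+V(t)$ in the following setting: $H_0$ is the Laplacian of a Zoll manifold or an anharmonic oscillator on $\mathbb{R}$, and $V(t)$ is a symmetric pseudodifferential operator of lower order than $H_0$, bounded with all its time derivatives. Hence the conclusions of Theorem \ref{C} hold, for all periods outside a set of dimension zero, for smooth periodic potentials on spheres. They also hold for the quantum Duffing equation
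$$
i\partial_tu=-\partial_x^2u+x^{2\ell}u+\sum_{j=0}^{2\ell-1}p_j(t/T)x^ju,\qquad \ell\ge2,
$$
with arbitrary real $p_j\in C^\infty(\mathbb{S})$.

The exceptional set in Theorem \ref{B} cannot be taken empty, or even countable.

\begin{theorem}\label{D}
For every $V$ in a residual subset of $C^\infty(\mathbb{S}\times\mathbb{T}^d,\mathbb{R})$ there is a dense $G_\delta$ set of periods $T$ for which the solution of Eq.(\ref{Sch}) with $u(0)=1$ is unbounded in $H^s$ for every $s>0$.
\end{theorem}

The plan of the proof has a parallel in the large twist theorem of Li, Liu and Sun \cite{LLS} for Duffing's equation. In their setting the twist of the Poincar\'e map is a positive power of the energy, and it produces only polynomially many resonances. It is therefore enough to make the perturbation smaller than a suitable negative power of the energy, and this is to be done by finitely many changes of variables, whatever the size of the coefficients. We arrange our changes of variables as they do and work with the monodromy operator, without using any result of \cite{LLS}. Since the quantum actions are discrete, the twist is measured with respect to $T$.

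Several other ingredients have antecedents. The lattice lemma in Section 3 is Bourgain's \cite{B2}, extended to all flat tori in \cite{BM}, and the normal form there is a variant of those in \cite{Del,BGMR}. Separating quasimodes by the speeds of their eigenvalues recalls Hassell \cite{Has}, and the exclusion of double resonances is familiar from Anderson localization \cite{BGo}. The contrast between measure and category is like that in \cite{DMS}. The main new point is Lemma \ref{count}, which counts the resonant periods with no information on individual eigenvalues and so allows the low modes to be far from integrable. The method needs a monodromy operator, and it does not cover two or more forcing frequencies.

Section 2 contains the large twist theorem. Theorems \ref{B} and \ref{C} are deduced from it in Section 3, and Theorem \ref{D} is proved in Section 4.

\section{The large twist theorem}

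Let $A$ and $\Pi_\Lambda$ be as above, and put $\Pi_\Lambda^\perp=1-\Pi_\Lambda$. Inner products are linear in the first argument. We write $O(\Lambda^{-\infty})$ for a quantity which is $O(\Lambda^{-N})$ for every $N$ as $\Lambda\to+\infty$.

Consider unitary operators $U(T)$ on $\cH$, where $T$ ranges over a compact interval $I$. We make two assumptions.

\medskip
\noindent{\bf (A1)} There is $\nu>0$ such that for every $\Lambda\ge2$ the rank of $\Pi_\Lambda$ is at most $\Lambda^\nu$, and the map $T\mapsto U(T)\Pi_\Lambda$ is $C^2$, with first and second derivatives of norm at most $\Lambda^\nu$.

\medskip
\noindent{\bf (A2)} There is $K\ge1$ such that for all $T\in I$ and all unit vectors $u\in\bigcup_\Lambda\Ran\Pi_\Lambda$ the number $\beta_T(u)=\langle iU'(T)u,U(T)u\rangle$ satisfies
\begin{equation}\label{twist}
K^{-1}\|u\|_1^2-K\le\beta_T(u)\le K\|u\|_1^2 .
\end{equation}

The number $\beta_T(u)$ is real because $\|U(T)u\|$ is constant. It is the speed at which the phase of $U(T)u$ turns as $T$ varies.

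We call $T$ \emph{$(\Lambda,\delta)$-resonant} if there are unit vectors $u,v\in\Ran\Pi_\Lambda$ and a number $z$ with $|z|=1$ such that
\begin{equation}\label{res}
\|U(T)u-zu\|\le\delta,\quad \|U(T)v-zv\|\le\delta,\quad |\beta_T(u)-\beta_T(v)|\ge1 .
\end{equation}
We call $T$ \emph{Diophantine} if there is $\tau\ge1$ such that $T$ is $(\Lambda,\Lambda^{-\tau})$-resonant for only finitely many integers $\Lambda\ge2$. Our first task is to show that nearly all parameters are of this kind.

\begin{lemma}\label{count}
For $\Lambda\ge2$ and $\delta>0$, the $(\Lambda,\delta)$-resonant parameters can be covered by at most $(64|I|+1)\Lambda^{6\nu}$ intervals of length $64\delta\Lambda^{2\nu}$. Consequently the parameters which are not Diophantine form a set of Hausdorff dimension zero.
\end{lemma}

\Proof Put $L=\Lambda^\nu$. Let $\mathcal{X}$ be the space of operators $X$ with $X=\Pi_\Lambda X\Pi_\Lambda$, with the Hilbert--Schmidt inner product. Its dimension $r$ is at most $L^2$. The formula
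$$
\cU(T)X=U(T)XU(T)^*
$$
defines an isometry of $\mathcal{X}$ into the space of all Hilbert--Schmidt operators. By (A1), $\|\cU'\|\le2L$ and $\|\cU''\|\le4L^2$.

Let $I'\subset I$ be an interval of length at most $1/(64L^4)$. Fix $T_*\in I'$ and put $D=\cU(T_*)^*\cU'(T_*)$, an operator on $\mathcal{X}$. Then
\begin{equation}\label{D1}
\|\cU(T)^*\cU'(t)-D\|\le8L^2|I'|\le\frac1{8L^2},\qquad T,t\in I'.
\end{equation}

Suppose that $I'$ contains $r+1$ resonant parameters $T_0,\dots,T_r$ with mutual distances at least $32\delta L^2$. Let $u_j,v_j$ be the vectors in (\ref{res}) for $T_j$, and put $X_j=\langle\,\cdot\,,v_j\rangle u_j$. This is a unit vector of $\mathcal{X}$. It does not change when $u_j$ and $v_j$ are multiplied by the same number of modulus one, so
\begin{equation}\label{D2}
\|\cU(T_j)X_j-X_j\|\le2\delta .
\end{equation}
Moreover,
\begin{align*}
\langle\cU'(T_j)X_j,\cU(T_j)X_j\rangle
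&=\langle U'(T_j)u_j,U(T_j)u_j\rangle+\overline{\langle U'(T_j)v_j,U(T_j)v_j\rangle}\\
&=-i\big(\beta_{T_j}(u_j)-\beta_{T_j}(v_j)\big).
\end{align*}
By (\ref{res}) and (\ref{D1}), it follows that
\begin{equation}\label{D3}
|\langle DX_j,X_j\rangle|\ge\frac78 .
\end{equation}

For $j\ne k$, since $\cU(T_k)^*\cU(T_k)$ is the identity of $\mathcal{X}$, we have
$$
\int_{T_k}^{T_j}\langle\cU(T_k)^*\cU'(t)X_j,X_k\rangle\,dt
=\langle\cU(T_j)X_j,\cU(T_k)X_k\rangle-\langle X_j,X_k\rangle .
$$
The right side has modulus at most $4\delta$ by (\ref{D2}). Dividing by $T_j-T_k$ and using (\ref{D1}), we get
\begin{equation}\label{D4}
|\langle DX_j,X_k\rangle|\le\frac{4\delta}{32\delta L^2}+\frac1{8L^2}=\frac1{4L^2}.
\end{equation}
By (\ref{D3}), (\ref{D4}) and $r\le L^2$, the matrix $(\langle DX_j,X_k\rangle)_{0\le j,k\le r}$ is strictly diagonally dominant, hence invertible. This is impossible, because $X_0,\dots,X_r$ are linearly dependent.

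Thus a maximal family of resonant parameters in $I'$ with mutual distances at least $32\delta L^2$ has at most $L^2$ members. The intervals of length $64\delta L^2$ centered at them cover all resonant parameters in $I'$. Since $I$ is a union of at most $64L^4|I|+1$ intervals $I'$, the first assertion follows.

Given $\sigma>0$, choose $\tau\ge1$ so large that $\sum_{\Lambda=2}^\infty\Lambda^{6\nu}(\Lambda^{2\nu-\tau})^\sigma<+\infty$. A parameter which is not Diophantine is $(\Lambda,\Lambda^{-\tau})$-resonant for infinitely many integers $\Lambda$. Hence these parameters form a set of $\sigma$-dimensional Hausdorff measure zero. \qed

\medskip
We can now state the large twist theorem.

\begin{theorem}\label{A}
Assume (A1) and (A2). Let $T$ be Diophantine, and put $U=U(T)$. Suppose that there are constants $a,b\ge1$ such that for every $N$
\begin{equation}\label{small}
\sup_{|n|\le\Lambda^N}\big\|\Pi^\perp_{a\Lambda^b}\,U^n\,\Pi_\Lambda\big\|=O(\Lambda^{-N}),\qquad\Lambda\to+\infty .
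\end{equation}
Then there is $a_1\ge1$ such that, uniformly over all Borel functions $g$ on the unit circle with $|g|\le1$,
\begin{equation}\label{barrier}
\big\|\Pi^\perp_{a_1\Lambda^{b^2}}\,g(U)\,\Pi_\Lambda\big\|=O(\Lambda^{-\infty})
\end{equation}
and
\begin{equation}\label{Sob}
\|g(U)u\|_s\le C_s\|u\|_{b^2s},\qquad s\ge0 .
\end{equation}
In particular, these bounds hold for $U^n$, uniformly in $n\in\mathbb{Z}$. Moreover, $U$ has an orthonormal basis of eigenvectors in $\cH^\infty$, and the finite sums of eigenvectors in $\cH^\infty$ are dense in every $\cH^s$.
\end{theorem}

Two comments may help in reading the proof.

\begin{remark}
The unperturbed map is $U(T)=e^{-iTA}$, for which $\beta_T(u)=\|u\|_1^2$. It rotates a state of energy $\Lambda$ through the angle $T\Lambda$, which sweeps out an interval of length $\Lambda|I|$. So $\Lambda$ takes the place of the large twist in \cite{LLS}, and (\ref{twist}) is the twist condition.
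\end{remark}

\begin{remark}
The smallness condition (\ref{small}) concerns high energies only. It says that almost nothing crosses a high band of energies in polynomial time. The conclusion (\ref{barrier}) says that almost nothing ever crosses a somewhat wider band. This barrier does the work of an invariant curve.
\end{remark}

Fix an exponent $\tau$ for the Diophantine parameter $T$. For large real $\Lambda$ define
$$
\Lambda_1=a\Lambda^b,\qquad \Lambda_2=3K^2\Lambda_1,\qquad \Lambda_3=a\Lambda_2^b,\qquad \Lambda_4=\lceil a(2\Lambda_3)^b\rceil ,
$$
$$
Q=\Pi_{2\Lambda_3}-\Pi_{\Lambda_3},\qquad \delta=\Lambda_4^{-\tau}.
$$
Then $\Lambda_3=a_1\Lambda^{b^2}$ with a constant $a_1\ge1$, and $\delta^{-1}$ lies between $\Lambda$ and a fixed power of $\Lambda$. Let $E(\cdot)$ be the spectral measure of $U$. The next lemma shows that a short arc of the spectrum cannot carry states from both sides of the band.

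\begin{lemma}\label{arc}
For every $N$ and all sufficiently large $\Lambda$, every arc $J$ of the unit circle of length at most $\delta/2$ satisfies
$$
\min\big\{\|E(J)\Pi_\Lambda\|,\ \|E(J)Q\|\big\}\le\Lambda^{-N}.
$$
\end{lemma}

\Proof Let $z$ be the midpoint of $J$. Fix a smooth function $f_0:\mathbb{R}\to[0,1]$ which equals $1$ on $[-\frac14,\frac14]$ and vanishes outside $[-\frac12,\frac12]$. Put $f(ze^{i\vartheta})=f_0(\vartheta/\delta)$ for $|\vartheta|\le\pi$. The Fourier coefficients of $f$ satisfy $|f_n|\le C_q\delta(1+\delta|n|)^{-q}$ for every $q$. Hence
$$
f(U)=\sum_{n\in\mathbb{Z}}f_nU^n,\qquad \sum_{n}|f_n|\le C,\qquad \sum_{|n|>\delta^{-2}}|f_n|=O(\Lambda^{-\infty}).
$$
To the terms with $|n|\le\delta^{-2}$ we apply (\ref{small}) at the levels $\Lambda$, $\Lambda_2$ and $2\Lambda_3$, taking adjoints at the second one. This gives, uniformly in $z$,
\begin{equation}\label{loc}
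\|\Pi^\perp_{\Lambda_1}f(U)\Pi_\Lambda\|+\|\Pi_{\Lambda_2}f(U)Q\|+\|\Pi^\perp_{\Lambda_4}f(U)Q\|=O(\Lambda^{-\infty}).
\end{equation}

Suppose that both norms in the statement exceed $\Lambda^{-N}$. Since $f=1$ on $J$, there are unit vectors $u_0\in\Ran\Pi_\Lambda$ and $v_0\in\Ran Q$ such that $f(U)u_0$ and $f(U)v_0$ have norm greater than $\Lambda^{-N}$. Let $u_1,v_1$ be the normalizations of these two vectors. Because of the support of $f$,
$$
\|Uu_1-zu_1\|\le\delta/2,\qquad\|Uv_1-zv_1\|\le\delta/2 .
$$
As $N$ is fixed, (\ref{loc}) shows that $u_1$ and $v_1$ lie within $O(\Lambda^{-\infty})$ of unit vectors
$$
u\in\Ran\Pi_{\Lambda_1},\qquad v\in\Ran(\Pi_{\Lambda_4}-\Pi_{\Lambda_2}).
$$
For large $\Lambda$ these satisfy the first two inequalities in (\ref{res}). By (\ref{twist}),
$$
\beta_T(v)-\beta_T(u)\ge K^{-1}\Lambda_2-K-K\Lambda_1=K(2\Lambda_1-1)\ge1 .
$$
So $T$ is $(\Lambda_4,\Lambda_4^{-\tau})$-resonant, which is false for large $\Lambda$. \qed

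\medskip
\noindent{\bf Proof of Theorem \ref{A}.}~Divide the circle into $O(\delta^{-1})$ disjoint arcs $J$ of length at most $\delta/2$. Since $g(U)=\sum_JE(J)g(U)E(J)$, Lemma \ref{arc} gives
$$
\|Qg(U)\Pi_\Lambda\|\le\sum_J\|QE(J)\|\,\|E(J)\Pi_\Lambda\|=O(\delta^{-1}\Lambda^{-N}).
$$
Here $N$ is arbitrary, so the left side is $O(\Lambda^{-\infty})$, uniformly in $g$. For an integer $j\ge0$, replacing $\Lambda$ by $2^{j/b^2}\Lambda$ replaces $\Lambda_3$ by $2^j\Lambda_3$ and enlarges the range of $\Pi_\Lambda$. Therefore
$$
\|(\Pi_{2^{j+1}\Lambda_3}-\Pi_{2^j\Lambda_3})g(U)\Pi_\Lambda\|\le C_N(2^{j/b^2}\Lambda)^{-N}.
$$
Summation over $j$ yields (\ref{barrier}).

For $s>0$ the spectral theorem gives
\begin{equation}\label{norm}
\|w\|_s^2=\|w\|^2+s\int_1^{\infty}M^{s-1}\|\Pi_M^\perp w\|^2\,dM .
\end{equation}
If $M=a_1\Lambda^{b^2}$ with $\Lambda\ge1$, then (\ref{barrier}) implies
$$
\|\Pi_M^\perp g(U)u\|\le\|\Pi_\Lambda^\perp u\|+C_N\Lambda^{-N}\|u\|.
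$$
Take $N>b^2s$ and change variables in (\ref{norm}). We obtain
$$
\|g(U)u\|_s^2\le C\|u\|^2+C\int_1^\infty\Lambda^{b^2s-1}\|\Pi_\Lambda^\perp u\|^2\,d\Lambda\le C'\|u\|_{b^2s}^2,
$$
which is (\ref{Sob}).

We turn to the eigenvectors. If the spectral measure of a vector $w$ has no atoms, Wiener's theorem shows that $\frac1n\sum_{j=0}^{n-1}\|\Pi_\Lambda U^jw\|^2\to0$ for each $\Lambda$, because $\Pi_\Lambda$ has finite rank. Also $\|\Pi_\Lambda^\perp U^jw\|\le\Lambda^{-s/2}\|U^jw\|_s$. Hence, for such a vector,
\begin{equation}\label{Wiener}
\sup_{j\ge0}\|U^jw\|_s<+\infty\ \text{ for some } s>0\quad\Longrightarrow\quad w=0 .
\end{equation}
The continuous spectral component of any $u\in\cH^\infty$ has the form $g(U)u$, so it vanishes by (\ref{Sob}) and (\ref{Wiener}). Thus $U$ has pure point spectrum, with eigenvalues $z_1,z_2,\dots$.

By (\ref{Sob}), each $E(\{z_j\})$ maps $\cH^\infty$ into itself. So every eigenspace contains a dense set of vectors from $\cH^\infty$, and the Gram--Schmidt process gives the required basis. Finally, for $u\in\cH^\infty$ the sums $\sum_{j\le m}E(\{z_j\})u$ converge to $u$ in $\cH$ and are bounded in every $\cH^s$. By interpolation they converge in every $\cH^s$. Since $\cH^\infty$ is dense in $\cH^s$, the last assertion follows. \qed

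\section{The proofs of Theorems \ref{B} and \ref{C}}

With the new time $\theta=t/T$, the equation becomes
\begin{equation}\label{resc}
i\partial_\theta u=TH(\theta)u .
\end{equation}
We write $U_T(\theta,\theta')$ for its propagator and $U(T)=U_T(1,0)$ for the monodromy operator. The twist condition follows from (H) alone.

\begin{lemma}\label{mono}
Under (H) the propagator exists and is bounded on each $\cH^s$, uniformly for $T>0$ and $\theta,\theta'\in[0,1]$. The family $U(T)$ satisfies (A1) and (A2) on every compact interval $I\subset(0,+\infty)$.
\end{lemma}

\Proof For each integer $m\ge1$, the operators $G(\theta)=(H(\theta)+c_0)^m$ form a $C^1$ family of isomorphisms $\cH^{2m}\to\cH$ with $GHG^{-1}=H$. Under these conditions Kato's theorem \cite{Kato} provides a unique unitary propagator, which preserves $\cH^{2m}$, is strongly continuous there, and solves (\ref{resc}) for data in $\cH^{2m}$. For data in $\cH^\infty$, the function $w=Gu$ satisfies
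$$
i\partial_\theta w=THw+i(\partial_\theta G)G^{-1}w .
$$
Hence $\|w(\theta)\|\le e^{C|\theta-\theta'|}\|w(\theta')\|$ with $C$ independent of $T$. This proves the bound on $\cH^{2m}$, and interpolation gives it on $\cH^s$.

On $\cH^\infty$ we have Duhamel's formula
$$
U_{T'}(\theta,\theta')-U_T(\theta,\theta')=-i(T'-T)\int_{\theta'}^\theta U_{T'}(\theta,\sigma)H(\sigma)U_T(\sigma,\theta')\,d\sigma .
$$
It shows first that the propagator is Lipschitz in $T$ as a map $\cH^{s+2}\to\cH^s$, and then that on $\cH^\infty$
\begin{equation}\label{der}
\partial_TU_T(\theta,\theta')=-i\int_{\theta'}^\theta U_T(\theta,\sigma)H(\sigma)U_T(\sigma,\theta')\,d\sigma .
\end{equation}
The factors under the integral can be differentiated in the same way. Thus $U(T)u$ is $C^2$ in $T$ for $u\in\cH^\infty$, with $\|U'(T)u\|\le C\|u\|_2$ and $\|U''(T)u\|\le C\|u\|_4$. This gives (A1) for a large $\nu$.

With $u(\sigma)=U_T(\sigma,0)u$, formula (\ref{der}) yields the familiar identity between the speed of the phase and the mean energy,
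$$
\beta_T(u)=\int_0^1\langle H(\sigma)u(\sigma),u(\sigma)\rangle\,d\sigma .
$$
By (H) and interpolation, $\|(H(\sigma)+c_0)^{1/2}u(\sigma)\|$ is uniformly comparable to $\|u(\sigma)\|_1$, and the latter is uniformly comparable to $\|u\|_1$. This proves (A2). \qed

\medskip
Let $\mathcal{E}$ be the set of all $T>0$ which are not Diophantine. By Lemmas \ref{count} and \ref{mono}, it has Hausdorff dimension zero.

\medskip
\noindent{\bf Proof of Theorem \ref{C}.}~Let $T\notin\mathcal{E}$ satisfy (\ref{teps}), and let $b>1$. For every $\sigma>0$,
$$
\|\Pi^\perp_{\Lambda^b}U(T)^n\Pi_\Lambda\|\le C_\sigma(1+|n|)\Lambda^{-(b-1)\sigma/2}.
$$
Since $\sigma$ is arbitrary, (\ref{small}) holds with $a=1$. Choose $b$ so that $b^2s\le s+\epsilon$. Theorem \ref{A} gives the basis of eigenvectors, and the required bound at the times $nT$. Lemma \ref{mono} extends the bound to all times. \qed

\medskip
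From now on $A=1-\Delta$ and $H(\theta)=-\Delta+V(\theta,\cdot)$ on $\mathbb{T}^d$, so that $\cH^s=H^s$ and (H) holds. To avoid any loss of derivatives, we must verify (\ref{small}) with $b=1$.

We normalize the volume of $\mathbb{T}^d$ to be one. Then the functions $e_k=e^{ik\cdot x}$, with $k$ in the dual lattice $\Gamma^*$, form an orthonormal basis. For $k,l\in\Gamma^*$ put
$$
\varrho(k,l)=|k-l|+\big||k|^2-|l|^2\big| .
$$
Let $B\ge2$. A \emph{$B$-chain} is a finite sequence of distinct points $k_0,k_1,\dots$ of $\Gamma^*$ with $\varrho(k_j,k_{j+1})\le B$. A set $S\subset\Gamma^*$ is \emph{$B$-isolated} if $\varrho(k,l)>B$ whenever $k\in S$ and $l\notin S$. The following lemma is from \cite{B2,BM}, and we include its short proof.

\begin{lemma}\label{chain}
There is $\kappa>0$, depending only on $\Gamma$, such that every $B$-chain has at most $B^\kappa$ points.
\end{lemma}

\Proof Let $L_r$ be the supremum of the number of points of a $B$-chain lying in an affine subspace of dimension $r$. Clearly $L_0=1$. Suppose that $L_{r-1}$ is finite, and put $\ell=BL_{r-1}$. Consider a chain with more than $L_{r-1}$ points in $k_0+\Sigma$, where $\Sigma$ is a linear subspace of dimension $r$.

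Each $k_j$ belongs to a string of $L_{r-1}+1$ consecutive points, and this string lies in no affine subspace of dimension $r-1$. Hence the differences $m=k_h-k_j$ within the string contain a basis $m_1,\dots,m_r$ of $\Sigma$. These differences satisfy
$$
|m|\le\ell,\qquad |k_j\cdot m|=\tfrac12\big||k_h|^2-|k_j|^2-|m|^2\big|\le\ell^2 .
$$
The product $m_1\wedge\dots\wedge m_r$ is a nonzero element of the lattice $\bigwedge^r\Gamma^*$, so its length is bounded below by a positive constant. Thus the vectors of the dual basis of $\Sigma$ have length at most $C\ell^{r-1}$, and the orthogonal projection of $k_j$ on $\Sigma$ has length at most $C\ell^{r+1}$.

Since $k_j-k_0\in\Sigma$, the whole chain lies in a ball of radius $2C\ell^{r+1}$. Therefore $L_r\le C'(BL_{r-1})^{d(d+1)}$. The lemma follows after $d$ steps, the constants being absorbed because $B\ge2$. \qed

\medskip
For the changes of variables we need a class of operators. If $X(\theta)$, $\theta\in\mathbb{S}$, has smooth matrix entries $X_{kl}=\langle Xe_l,e_k\rangle$, put
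$$
|X|_p=\sum_{m\in\Gamma^*}(1+|m|)^p\,\sup_{k,\theta}\ \max_{0\le q\le p}|\partial_\theta^qX_{k+m,k}(\theta)|,\qquad p=0,1,\dots .
$$
Our operators will depend on $B\ge2$, on a $B$-isolated set $S$, and on $T$ in a fixed compact interval $I\subset(0,+\infty)$. For $r\ge0$ we write $X\in F(r)$ if, for every $p$, $X$ is continuous in $T$ in the norm $|\cdot|_p$ and
$$
|X|_p\le C_pB^{-r}
$$
with $C_p$ independent of $B$, $S$ and $T$. Multiplication by $V$ belongs to $F(0)$.

\begin{lemma}\label{alg}
Let $X\in F(r)$ and $Y\in F(r')$.\\
(1) $X^*$ and $\partial_\theta X$ belong to $F(r)$, and $XY\in F(r+r')$.\\
(2) $e^{tX}-1\in F(r)$, uniformly for $|t|\le1$.\\
(3) $X(\theta)$ is a smooth family of bounded operators on each $H^s$.\\
(4) An operator made of some of the entries $X_{kl}$ with $|k-l|\ge\rho>0$ has norm at most $\rho^{-p}|X|_p$ on $L^2$.
\end{lemma}

\Proof Leibniz's rule and $1+|m+m'|\le(1+|m|)(1+|m'|)$ give $|XY|_p\le2^p|X|_p|Y|_p$. This yields (1), and (2) follows from the exponential series. For (3) and (4), write $X$ as the sum of its diagonals $k-l=m$. The $m$-th diagonal has norm at most $(1+|m|)^s\sup_k|X_{k+m,k}|$ on $H^s$. \qed

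\medskip
Let $P_S$ be the orthogonal projection onto the closed span of the $e_k$, $k\in S$. The next proposition decouples $S$ from its complement to any order.

\begin{proposition}\label{Prop}
For every integer $N\ge0$ there is a unitary $\Phi(\theta)$ with $\Phi-1\in F(1)$ such that the substitution $u=\Phi(\theta)w$ turns (\ref{resc}) into
\begin{equation}\label{NF}
i\partial_\theta w=T\big(-\Delta+Z(\theta)+R(\theta)\big)w .
\end{equation}
Here $Z\in F(0)$ and $R\in F(N)$ are self-adjoint, and $Z$ commutes with $P_S$.
\end{proposition}

\Proof For $N=0$ take $\Phi=1$, $Z=0$ and $R=V$. Assume the assertion for $N$, and split $R=R_0+R_1+R_2$ as follows. The operator $R_0$ consists of the entries $R_{kl}$ with $k,l$ both in $S$ or both outside $S$. Of the other entries, $R_1$ takes those with $|k-l|\ge B/2$ and $R_2$ takes the rest. All three operators are self-adjoint and belong to $F(N)$. Moreover $|R_1|_p\le2B^{-1}|R|_{p+1}$, so $R_1\in F(N+1)$.

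Since $S$ is $B$-isolated, $\big||k|^2-|l|^2\big|>B/2$ for the entries of $R_2$. For these entries put
$$
X_{kl}=-\frac{(R_2)_{kl}}{|k|^2-|l|^2},
$$
and put $X_{kl}=0$ otherwise. Then $X^*=-X$, $X\in F(N+1)$ and $[-\Delta,X]=-R_2$. Consequently, on smooth functions,
$$
e^{-X}(-\Delta)e^X=-\Delta-\int_0^1e^{-tX}R_2e^{tX}\,dt .
$$
The substitution $w=e^Xw_+$ therefore leads to an equation of the form (\ref{NF}), with $Z_+=Z+R_0$ and
\begin{align*}
R_+={}&R_1+\big(e^{-X}(Z+R)e^X-(Z+R)\big)\\
&+\int_0^1\big(R_2-e^{-tX}R_2e^{tX}\big)\,dt-\frac iT\,e^{-X}\partial_\theta e^X .
\end{align*}
Each of the four terms is self-adjoint and belongs to $F(N+1)$, by Lemma \ref{alg}. Taking $\Phi_+=\Phi e^X$ completes the induction. \qed

\medskip
Put $\Phi_0=\Phi(0)$, and let $U_0$ be the monodromy operator of (\ref{NF}) with $R$ omitted. It is unitary and commutes with $P_S$. By Duhamel's formula and the periodicity of $\Phi$,
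\begin{equation}\label{approx}
\|U(T)^n-\Phi_0U_0^n\Phi_0^*\|\le C_N|n|B^{-N},\qquad n\in\mathbb{Z}.
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{B}.}~Let $T\notin\mathcal{E}$. For large $\Lambda$ put $B=\Lambda^{1/(\kappa+1)}$. Let $S$ be the set of all points on $B$-chains which start in $\{k:1+|k|^2\le2\Lambda\}$. By its definition $S$ is $B$-isolated. By Lemma \ref{chain}, $|k|^2$ changes by at most $B^{\kappa+1}=\Lambda$ along a chain, so
$$
\Pi_{2\Lambda}\le P_S\le\Pi_{3\Lambda}.
$$
Apply Proposition \ref{Prop} with any fixed $N$. The operators $(1-P_S)\Phi_0^*\Pi_\Lambda$ and $\Pi_{4\Lambda}^\perp\Phi_0P_S$ involve only entries with $|k-l|\ge\sqrt\Lambda/4$. Their norms are therefore $O(\Lambda^{-\infty})$, by Lemma \ref{alg}. Since $U_0$ commutes with $P_S$, (\ref{approx}) gives
$$
\|\Pi_{4\Lambda}^\perp U(T)^n\Pi_\Lambda\|\le C_N|n|\Lambda^{-N/(\kappa+1)}+O(\Lambda^{-\infty}),
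$$
where the last term is uniform in $n$. As $N$ is arbitrary, (\ref{small}) holds with $a=4$ and $b=1$.

By Theorem \ref{A}, the powers $U(T)^n$, $n\in\mathbb{Z}$, are uniformly bounded on $H^s$. By Lemma \ref{mono}, so are the operators $U_T(\theta,0)$, $\theta\in\mathbb{R}$, and their inverses. This is the two-sided estimate.

A smooth eigenvector of $U(T)$ with eigenvalue $e^{-i\lambda T}$ is the initial value of a smooth solution $e^{-i\lambda t}\phi(t,x)$, where $\phi$ has period $T$ in $t$. Theorem \ref{A} provides an orthonormal basis of smooth eigenvectors, and shows that finite sums of smooth eigenvectors are dense in $H^s$. By the estimate just proved, every solution in $H^s$ is then a limit of quasi-periodic solutions, uniformly on $\mathbb{R}$. Hence it is almost periodic. \qed

\section{The proof of Theorem \ref{D}}

For $s,M>0$ let $\mathcal{B}(s,M)$ be the set of pairs $(V,T)$ whose monodromy operator $U$ satisfies $\|U^ne_0\|_s\le M$ for all $n\ge0$. This set is closed, because $U^ne_0\in L^2$ depends continuously on $(V,T)$ and the $H^s$ norm is lower semicontinuous on $L^2$.

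We will show that $\mathcal{B}(s,M)$ has no interior. Then the complement of $\bigcup_{j\ge1}\mathcal{B}(1/j,j)$ is a dense $G_\delta$ set. By the Kuratowski--Ulam theorem, its section over $V$ is a dense $G_\delta$ set for a residual set of $V$, which is the assertion of Theorem \ref{D}.

Suppose, to the contrary, that there are $V$, an integer $p\ge1$, a number $\rho>0$ and a compact interval $I$ of positive length such that
\begin{equation}\label{open}
(V+W,T)\in\mathcal{B}(s,M)\quad\text{whenever } \|W\|_{C^p}\le\rho \text{ and } T\in I .
\end{equation}
Below, $U_T(\theta)=U_T(\theta,0)$ and $U(T)$ refer to the potential $V$.

\medskip
\noindent\emph{Step 1: a continuous eigenvalue.} Let $\mu_T$ be the spectral measure of $e_0$ for $U(T)$. It is weakly continuous in $T$, so $(T,z)\mapsto\mu_T(\{z\})$ is upper semicontinuous. Hence $T\mapsto\max_{z\in J}\mu_T(\{z\})$ is upper semicontinuous for each closed arc $J$. By Baire's theorem there is an interior point $T_0$ of $I$ at which this function is continuous for all closed arcs $J$ whose end points have rational arguments.

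By (\ref{open}) and (\ref{Wiener}), $\mu_{T_0}$ has an atom $z_0$, say of mass $\alpha>0$. Choose such an arc $J$, with $z_0$ in its interior, so short that $\mu_{T_0}(J)<5\alpha/4$. For $T$ in a closed neighborhood of $T_0$ there is then a point $z(T)\in J$ with
\begin{equation}\label{atom}
\mu_T(\{z(T)\})\ge\frac{7\alpha}8,\qquad \mu_T(J)\le\frac{5\alpha}4 .
\end{equation}
These inequalities determine $z(T)$ uniquely. Its graph is closed by upper semicontinuity, so $z(T)$ is continuous, and $z(T_0)=z_0$.

\medskip
\noindent\emph{Step 2: a resonant high mode.} Let $B$ be a large integer; the symbol $o(1)$ refers to $B\to+\infty$. The ball $|k|\le B^{d+3}$ contains at least $cB^{d(d+3)}$ points of $\Gamma^*$. There are $O(B^d)$ vectors $m\in\Gamma^*$ with $0<|m|\le B$, and each slab $|k\cdot m|\le B^2$ contains $O(B^{2+(d-1)(d+3)})$ of these points. So some $k\in\Gamma^*$ in the ball lies in none of the slabs. For this point,
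$$
B\le|k|\le B^{d+3},\qquad \big||k+m|^2-|k|^2\big|>B^2\quad(0<|m|\le B).
$$
In particular, $S=\{k\}$ is $B$-isolated.

Apply Proposition \ref{Prop} with $N=2p(d+3)+2$, and put $n=B^{N-1}$. Then $U_0e_k=e^{-i\varphi(T)}e_k$, where
$$
\varphi(T)=T|k|^2+T\int_0^1Z_{kk}(\theta)\,d\theta=T|k|^2+O(1)
$$
is continuous in $T$. On the other hand, $z(T)$ has a bounded continuous argument. By the intermediate value theorem there is $T=T_0+O(|k|^{-2})$ with $e^{-i\varphi(T)}=z(T)$.

Fix this $T$, and write $z=z(T)$ and $U=U(T)$. From (\ref{approx}) and $\Phi-1\in F(1)$ we get
\begin{equation}\label{high}
\max_{0\le j\le n}\|U^je_k-z^je_k\|=o(1).
\end{equation}
Put $\psi=\frac1n\sum_{j=0}^{n-1}\bar z^jU^je_0$. Then $\|\psi\|\le1$ and
$$
\langle\psi,e_0\rangle=\int\frac1n\sum_{j=0}^{n-1}(\bar z\zeta)^j\,d\mu_T(\zeta).
$$
The integrand equals $1$ at $\zeta=z$ and has modulus at most $1$. It is $O(1/n)$ outside $J$, because $z\to z_0$. By (\ref{atom}), for large $B$,
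\begin{equation}\label{low}
|\langle\psi,e_0\rangle|\ge\frac{7\alpha}8-\frac{3\alpha}8-o(1)\ge\frac\alpha3 .
\end{equation}

\medskip
\noindent\emph{Step 3: coupling the two states.} Let $w(\theta,x)=e^{i(k\cdot x-T|k|^2\theta)}$. By Duhamel's formula, for $\theta\ge0$ both $\|U_T(\theta)e_k-w(\theta)\|$ and $\|U_T(\theta)e_0-e_0\|$ are at most $T\theta\sup|V|$. Since $|w|=1$, it follows that
$$
\langle w(\theta)U_T(\theta)\psi,U_T(\theta)e_k\rangle=\langle\psi,e_0\rangle+O(\theta),
$$
uniformly in $B$. Choose $\theta_0\in(0,1)$, independent of $B$, such that the error term is at most $\alpha/12$ on $[0,\theta_0]$. Fix a smooth function $\chi\not\equiv0$ with $0\le\chi\le1$ and support in $(0,\theta_0)$, and put $\eta=\frac\alpha8\int\chi$. By (\ref{low}), one of the two functions $W=\chi\,\mathrm{Re}\,w$ and $W=\chi\,\mathrm{Im}\,w$ satisfies
\begin{equation}\label{coup}
\left|\int_0^1\langle W(\theta)U_T(\theta)\psi,U_T(\theta)e_k\rangle\,d\theta\right|\ge\eta .
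\end{equation}
Extend this $W$ periodically in $\theta$. Then $|W|\le1$ and $\|W\|_{C^p}=O(|k|^{2p})=o(n)$. So, with $\epsilon=\eta/(Tn)$, (\ref{open}) applies to $V+\epsilon W$ when $B$ is large.

Let $\tilde u$ be the solution of (\ref{resc}) with the potential $V+\epsilon W$ and $\tilde u(0)=e_0$. Then $\|\tilde u(\theta)-U_T(\theta)e_0\|\le\epsilon T\theta$ and
$$
\langle\tilde u(n),U^ne_k\rangle=-i\epsilon T\int_0^n\langle W(\theta)\tilde u(\theta),U_T(\theta)e_k\rangle\,d\theta .
$$
Replacing $\tilde u(\theta)$ by $U_T(\theta)e_0$ changes the right side by at most $(\epsilon Tn)^2/2=\eta^2/2$. By periodicity and (\ref{high}),
$$
\frac1n\int_0^n\langle WU_T(\theta)e_0,U_T(\theta)e_k\rangle\,d\theta=\int_0^1\langle WU_T(\theta)\psi,U_T(\theta)e_k\rangle\,d\theta+o(1).
$$
Using (\ref{coup}), and (\ref{high}) once more, we find
$$
|\langle\tilde u(n),e_k\rangle|\ge\eta^2-\frac{\eta^2}2-o(1)\ge\frac{\eta^2}3 .
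$$
Thus $\|\tilde u(n)\|_s\ge B^s\eta^2/3$. Since $\eta$ does not depend on $B$, this exceeds $M$ for large $B$, contrary to (\ref{open}). Theorem \ref{D} is proved. \qed

\end{document}
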